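\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Real}{{\mathbb R}}
\newcommand{\Rational}{{\mathbb Q}}
\newcommand{\Integral}{{\mathbb Z}}
\newcommand{\ud}{{\mathrm{d}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}

\title[Virtual Euler classes in all dimensions]{Virtual realization of Euler classes\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

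\begin{abstract}
We prove a virtual converse to the Milnor--Wood inequality, up to a constant, for every cubulated hyperbolic group. Each rational second cohomology class of sufficiently small norm restricts, on some finite-index subgroup, to the Euler class of a smooth action on the circle. This applies to closed hyperbolic $3$--manifolds and to closed arithmetic hyperbolic manifolds of simplest type in every dimension. The same statement holds with the Euler class replaced by any non-nilpotent rational class of positive even degree, or any nonzero rational class of odd degree at least $3$, on any connected complex.
\end{abstract}

\maketitle

\section{Introduction}

An orientation-preserving action of a group $G$ on the circle has a real Euler class in $H^2(G;\Real)$. The Milnor--Wood inequality \cite{Milnor,Wood} confines this class to the ball of radius $1/2$ for the Gromov norm $\|\cdot\|_\infty$. If $G$ is the fundamental group of an oriented closed hyperbolic $3$--manifold, this ball is the unit ball of the dual Thurston norm \cite{Gabai}. In that case, every transversely oriented taut foliation yields a circle action with the same Euler class; see \cite{CD} and \cite[Proposition 7.1]{BH}.

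Thurston's Euler class one conjecture \cite{Thurston} predicted that taut foliations realize all the even lattice points on the boundary of the ball. Yazdi disproved it \cite{Yazdi,GY}. Liu then showed that it fails in some finite cover of every closed hyperbolic $3$--manifold, even for weakly fillable contact structures \cite{Liu_fillable}. Yazdi proposed that each class should instead become realizable in a suitable finite cover \cite[Question 9.4]{Yazdi}. Liu confirmed this for boundary points under a hypothesis on Alexander polynomials \cite{Liu_criterion}. See \cite{Xie} for graph manifolds, and \cite{Yazdi_survey} for a survey that includes circle actions.

For circle actions, the virtual realization problem makes sense in every dimension.

\begin{question}\label{question}
Which rational classes in $H^2(G;\Real)$ restrict, on some finite-index subgroup of $G$, to the Euler class of an action on the circle?
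\end{question}

Restriction to a finite-index subgroup preserves the Gromov norm, so the Milnor--Wood bound remains necessary. We show that, for a large class of negatively curved groups, any further obstruction disappears near the origin.

A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Cubulated word-hyperbolic groups include the fundamental groups of closed hyperbolic $3$--manifolds \cite{KM,BW}, those of closed arithmetic hyperbolic manifolds of simplest type in all dimensions \cite{BHW,BW}, and finitely presented $C'(1/6)$ groups \cite{Wise_sc}.

\begin{theorem}\label{main_euler}
For every cubulated word-hyperbolic group $G$, there is some $\epsilon>0$ with the following property. If $e\in H^2(G;\Rational)$ and $\|e\|_\infty<\epsilon$, then some finite-index subgroup $G'$ of $G$ acts on the circle by orientation-preserving $C^\infty$ diffeomorphisms with real Euler class $e|_{G'}$.
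\end{theorem}

The only property of the Euler class that enters the proof is that its powers do not vanish. Theorem \ref{main_euler} is thus a case of a general realization theorem.

Let $Z$ be a connected CW complex. Let $u=(u_j)$ be a family of classes $u_j\in H^{k_j}(Z;\Rational)$ of degrees $k_j\geq2$, with finitely many in each degree. We call $(Z,u)$ \emph{admissible} in each of the following cases.
\begin{itemize}
\item[(A)] The family consists of one nonzero class of odd degree.
\item[(B)] The family consists of one class of even degree, all of whose powers are nonzero.
\item[(C)] The ring $H^*(Z;\Rational)$ is the free graded-commutative algebra on the $u_j$.
\end{itemize}

\begin{theorem}\label{main_general}
Let $G$ be a cubulated word-hyperbolic group, and let $(Z,u)$ be admissible. Then the origin of the finite-dimensional space $\bigoplus_j H^{k_j}(G;\Real)$ has a neighborhood with the following property. For every rational point $(e_j)$ in it, there are a finite-index subgroup $G'$ of $G$ and a map $g\colon BG'\to Z$, such that
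$$g^*u_j=e_j|_{G'}\quad\text{for all }j.$$
\end{theorem}

\begin{corollary}\label{main_corollary}
Let $M$ be a closed aspherical smooth manifold whose fundamental group is cubulated and word-hyperbolic.
\begin{enumerate}
\item Let $\eta$ be any oriented circle bundle over $M$. For every sufficiently large integer $l$, the pullback of $\eta$ to some finite cover is the $l$--th tensor power of a circle bundle that has a smooth foliation transverse to the fibers.
\item Let $N$ be any oriented connected closed manifold of odd dimension $k\geq3$. Every sufficiently small class in $H^k(M;\Rational)$ becomes, on some finite cover, the pullback of the orientation class of $N$ by a map to $N$.
\item Any sufficiently small classes $e_j\in H^{2j}(M;\Rational)$, $j\geq1$, become the Miller--Morita--Mumford classes of a surface bundle over some finite cover.
\end{enumerate}
\end{corollary}

The closest precedents for Theorem \ref{main_general} concern the top degree. Gaifullin constructed manifolds whose finite covers dominate all oriented closed manifolds of the same dimension, including hyperbolic examples up to dimension $4$ \cite{Gaifullin}. Sun proved that all closed hyperbolic $3$--manifolds have this property \cite{Sun}; see also \cite{LS}. In the top degree, the cohomology of every connected cover is a line, so it suffices to produce a nonzero class. In lower degrees the cohomology can grow with the cover, and we have to produce a prescribed vector in the larger space.

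Our constant $\epsilon$ depends on $G$, and we do not obtain the sharp value. In particular, Theorem \ref{main_euler} does not settle Yazdi's question about taut foliations. See Section \ref{Sec-discussion}.

\subsection*{Ingredients}
The proof has three parts.

The first part is a lifting criterion (Lemma \ref{lifting}). For homological reasons, the desired map to $Z$ always exists as a multivalued map. We want to select a single-valued branch on a finite unramified cover. This is possible if the given classes are pulled back by a map that is nearly constant on each member of a sparse cover of the cube complex by convex sets. Sparse means that every ball of radius $R$ meets at most $m$ members, where $R$ is large compared with $m$. Hyperbolicity then lets us remove the monodromy of the branches, one multiplicity at a time, by subgroup separability. Solving matching problems in finite covers is an idea that we take from Gaifullin \cite{Gaifullin} and Agol \cite{Agol}.

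The second part writes every class, virtually, as a combination of products of classes dual to quasiconvex walls (Lemma \ref{generation}). For congruence arithmetic hyperbolic manifolds and low degrees, Bergeron, Millson, and Moeglin proved a result of this kind with totally geodesic cycles \cite{BMM}. Our argument uses the first part, together with a variant of the canonical retraction of Haglund and Wise \cite{HW}.

The third part is the decisive one. The walls in such an expression can always be moved far apart by passing to a cover and splitting them into more families. However, this increases $m$, and the criterion is never met. We show that a product of at least two wall classes can be rewritten with arbitrarily distant walls and a \emph{fixed} number of families (Lemma \ref{spreading}). We cut the product into pieces, and arrange that each piece has many cohomologous copies at different levels of a cover. This step is reminiscent of Liu's medley construction \cite{Liu_criterion}. Wise's malnormal special quotient theorem keeps the size of each copy bounded while the number of levels grows. A theorem on independent transversals in graphs then selects one copy of each piece, all far from one another.

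\subsection*{Organization}
Section \ref{Sec-preliminary} fixes conventions for cube complexes and walls. Sections \ref{Sec-lifting}, \ref{Sec-generation}, and \ref{Sec-spreading} carry out the three parts above. Section \ref{Sec-main} combines them, and Section \ref{Sec-discussion} examines the hypotheses.

\section{Preliminary}\label{Sec-preliminary}

Until Section \ref{Sec-main}, $X$ denotes a compact connected nonpositively curved cube complex with word-hyperbolic fundamental group $G$ and universal cover $\tilde X$. In particular, $G$ is torsion-free and $X$ is a model of $BG$.

\subsection{Convex subcomplexes and finite covers}
Distances and geodesics in $\tilde X$ are taken in the $1$--skeleton, and balls are sets of vertices. Fix $\delta\geq1$ such that the Gromov products of vertices satisfy
\begin{equation}\label{gromov}
(x|z)_o\geq\min\{(x|y)_o,(y|z)_o\}-\delta,\qquad (x|y)_o\geq\dist(o,[x,y])-\delta
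\end{equation}
for every geodesic $[x,y]$.

A full subcomplex is \emph{convex} if it contains all geodesics between its vertices. Nonempty convex subcomplexes are contractible. For convex $C$, the union $C^{+1}$ of the closed cubes that meet $C$ is convex \cite{HW}. Write $C^{+r}$ for the $r$--th iterate. It contains every cube with a vertex within $r-1$ of $C$, and its vertices are within $r\dim X$ of $C$. A subcomplex is \emph{$\kappa$--quasiconvex} if geodesics between its vertices stay within $\kappa$ of it. Its convex hull then lies within a distance of it that depends only on $\kappa$ and $X$ \cite{Haglund}.

We say that $X$ is \emph{directly special} if its hyperplanes are two-sided, and there are no self-intersections, self-osculations, or inter-osculations of hyperplanes; see \cite[Section 2.1]{Shepherd}. Every cubulated word-hyperbolic group has a finite-index subgroup which is the fundamental group of a compact directly special cube complex \cite{Agol}, \cite[Proposition 3.10]{HW}. We use the following consequences. They also apply to the finite-index subgroups of $G$.

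\begin{theorem}\label{virtual}
\leavevmode
\begin{enumerate}
\item Every quasiconvex subgroup of $G$ is separable.
\item Every quasiconvex subgroup of $G$ is malnormal in some finite-index subgroup that contains it.
\item Let $H_1,\dots,H_s$ be a malnormal family of quasiconvex subgroups of $G$. There are finite-index normal subgroups $\dot H_i$ of $H_i$ with the following property. Given any finite-index normal subgroups $H_i'$ of $H_i$ contained in $\dot H_i$, some finite-index normal subgroup $G'$ of $G$ satisfies $G'\cap H_i=H_i'$ for all $i$.
\end{enumerate}
\end{theorem}

Statement (1) is from \cite{HW}, and (2) is from \cite[Theorem 9.3]{HrW}. Statement (3) follows from the malnormal special quotient theorem \cite{Wise_book,AGM}; see \cite[Theorem 1.4]{Shepherd}.

\begin{definition}
An indexed family $(C_i)_{i\in I}$ of nonempty convex subcomplexes of $\tilde X$ is \emph{$(m,R)$--sparse} if every ball of radius $R$ meets $C_i$ for at most $m$ indices $i$. It is a \emph{cover} if every cube lies in some $C_i$. It is \emph{$G'$--invariant} if $G'$ acts on $I$ and $C_{\gamma i}=\gamma C_i$.
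\end{definition}

\subsection{Walls and their classes}
Let $\cH^*$ be the direct limit of the rings $H^*(G';\Rational)$ under restriction, where $G'$ ranges over the finite-index subgroups of $G$. Each of these rings embeds in $\cH^*$, and $G$ acts on $\cH^*$ by conjugation. The transfer of $\omega\in H^*(G';\Rational)$ to $G$ equals $\sum_{\gamma\in G/G'}\gamma\omega$ in $\cH^*$.

For cup products we use the following model. The ordered tuples of vertices of $\tilde X$ that lie in a common cube form a contractible simplicial set with a free $G$--action. Hence the $G'$--invariant rational functions on such tuples compute $H^*(G';\Rational)$, with the usual coboundary $\ud$ and the Alexander--Whitney product.

\begin{definition}
A \emph{wall} $w$ consists of a nonempty convex subcomplex $N_w$ of $\tilde X$, its \emph{carrier}, and a function $h_w\colon\tilde X^{(0)}\to\{0,1\}$ which is constant on every cube not contained in $N_w$. A \emph{wall system} is an indexed family $\cW$ of walls, equivariant under a finite-index subgroup of $G$, such that each vertex lies in $N_w$ for only finitely many $w\in\cW$. Its \emph{wall class} is
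$$[\cW]=\Big[\sum_{w\in\cW}\ud h_w\Big]\in\cH^1.$$
A \emph{subsystem} is a subset of $\cW$ that is invariant under some finite-index subgroup. The system is \emph{$R$--separated} if $\dist(N_w,N_{w'})>R$ whenever $w\neq w'$.
\end{definition}

For example, a cooriented hyperplane is a wall. Wall classes are permuted by $G$. Note that $\ud h_w\smile\ud h_v=0$ if $N_w$ and $N_v$ are disjoint.

A \emph{pointed wall} is a pair $(w,x)$ with $x$ a vertex of $N_w$. A wall system has finitely many orbits of pointed walls. Hence the stabilizer of $w$ acts cocompactly on $N_w$, and is quasiconvex.

\begin{lemma}\label{orbits}
For any wall system $\cW$ and any $R$, there is a finite-index subgroup whose orbits in $\cW$ are all $R$--separated.
\end{lemma}

\begin{proof}
Let $H$ be the stabilizer of $w\in\cW$. By cocompactness and local finiteness, the elements $\gamma\notin H$ with $\dist(N_w,N_{\gamma w})\leq R$ form finitely many double cosets of $H$. By separability, some finite-index subgroup containing $H$ misses them all. Do this for one wall in each orbit, and take the normal core of the intersection.
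\end{proof}

\begin{lemma}\label{chambers}
Let $\cW_1,\dots,\cW_n$ be $2R$--separated wall systems, equivariant under $G'$. Then there is a $G'$--invariant $(2^n,R)$--sparse cover, each member $C$ of which has a vertex $x$ with the following property. For every vertex $y$ of $C$ and every $i$, at most one $w\in\cW_i$ satisfies $h_w(x)\neq h_w(y)$.
\end{lemma}

\begin{proof}
For $t\in\{0,1\}$, let $w^t$ be the full subcomplex on the vertices that lie in $N_w$ or in $h_w^{-1}(t)$. A geodesic can leave and reenter $w^t$ only through the convex set $N_w$, so $w^t$ is convex. To a vertex $x$ associate
$$C(x)=\bigcap_w w^{h_w(x)},$$
where $w$ ranges over all $n$ systems. Index these convex subcomplexes by the sign vectors $(h_w(x))_w$. Every cube at $x$ lies in $C(x)$, so they form a cover.

A ball of radius $R$ meets at most $n$ carriers. For each of the other walls, $h_w$ is constant on the ball, and this constant equals $h_w(x)$ if $C(x)$ meets the ball. So at most $2^n$ members meet the ball. Finally, if $y\in C(x)$ and $h_w(y)\neq h_w(x)$, then $y\in N_w$. This happens for at most one wall of each system.
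\end{proof}

\section{Maps that are small on a sparse cover virtually lift}\label{Sec-lifting}

This section supplies the criterion by which we produce maps to $Z$.

\begin{lemma}\label{lifting}
Let $(Z,u)$ be admissible, let $B$ be an oriented connected closed Riemannian manifold with classes $c_j\in H^{k_j}(B;\Rational)$, and let $m\geq1$. There are a constant $\varepsilon>0$, which does not depend on $X$, and a constant $R(X,m)$, which depends only on $X$ and $m$, with the following property.

Let $G'$ have finite index in $G$. Let $(C_i)_{i\in I}$ be a $G'$--invariant $(m,R(X,m))$--sparse cover. Let $F\colon\tilde X\to B$ be a $G'$--invariant continuous map such that every $F(C_i)$ has diameter less than $\varepsilon$. Then there are a finite-index subgroup $G''$ of $G'$ and a map $g\colon\tilde X/G''\to Z$, such that
\begin{itemize}
\item $g^*u_j=F^*c_j$ in $H^*(G'';\Rational)$ for all $j$, and
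\item $g_*\colon G''\to\pi_1(Z)$ is trivial on the stabilizer of every $i\in I$.
\end{itemize}
\end{lemma}

The proof needs two lemmas from homotopy theory, followed by two from hyperbolic geometry. Put $b=\dim B$.

\begin{lemma}\label{fibration}
There are a fibration $p\colon Y\to B$ with path-connected fiber and a map $q\colon Y\to Z$, such that $q^*u_j=p^*c_j$ for all $j$, and $p_*\colon H_b(Y;\Rational)\to H_b(B;\Rational)$ is onto.
\end{lemma}

\begin{proof}
Let $K=\prod_jK(\Rational,k_j)$, and let $Y$ be the homotopy pullback of $c\colon B\to K$ and $u\colon Z\to K$. The fiber of $p$ is the homotopy fiber of $u$. It is path-connected because $K$ is simply connected. It remains to check the surjectivity.

In case (A), $K=K(\Rational,k)$ is a mapping telescope of $k$--spheres. By Thom's theorem, there is a map to $Z$ from an oriented closed $k$--manifold $P$ on which $u$ is nonzero. The maps from $B$ and $P$ to $K$ factor up to homotopy through one sphere of the telescope, and $P\to S^k$ has nonzero degree. Make the two maps to $S^k$ transverse. Their fiber product is an oriented closed $b$--manifold that maps to $Y$. Its degree over $B$ is, up to sign, the degree of $P\to S^k$.

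In case (B), $Y\to B\times Z$ is a principal fibration whose fiber $K(\Rational,k-1)$ is a rational homology $(k-1)$--sphere. Its Euler class is $\pm(u-c)$. Choose $l$ with $kl>b$, and $z\in H_{kl}(Z;\Rational)$ with $\langle u^l,z\rangle=1$. Put
$$\zeta=\Big(\sum_{i=0}^{l}c^iu^{l-i}\Big)\frown([B]\times z)\in H_b(B\times Z;\Rational).$$
Then $(u-c)\frown\zeta=(u^{l+1}-c^{l+1})\frown([B]\times z)=0$. By the Gysin sequence, $\zeta$ comes from $H_b(Y;\Rational)$. Its image in $H_b(B;\Rational)$ is $[B]$.

In case (C), $u$ is a rational homology equivalence onto a simply connected space. Its homotopy fiber is therefore rationally acyclic, so $p$ is a rational homology equivalence.
\end{proof}

\begin{lemma}\label{multisection}
For $p\colon Y\to B$ as above, there are a triangulation of $B$, a map $\psi\colon B\to B$ homotopic to the identity, and an integer $D\geq1$, with the following property. Each simplex $\sigma$ carries an unordered $D$--tuple $\mu(\sigma)$ of maps $s\colon\sigma\to Y$ with $p\circ s=\psi|_\sigma$, such that $\mu(\sigma)$ restricts to $\mu(\sigma')$ on every face $\sigma'$ of $\sigma$.
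\end{lemma}

\begin{proof}
We first allow signed multiplicities. By Thom's theorem, there is a map $\beta\colon P\to Y$ from an oriented closed $b$--manifold, such that $p\beta$ has nonzero degree. By general position and homotopy lifting, we may assume that $p\beta$ is simplicial and injective on each simplex. For a $b$--simplex $\sigma$ of $B$, form the rational combination of sections
$$\nu(\sigma)=\frac{1}{\deg(p\beta)}\sum_{\tau}\pm\,\beta\circ(p\beta|_\tau)^{-1}.$$
Here $\tau$ ranges over the simplices of $P$ above $\sigma$, with the orientation signs. The coefficients sum to $1$.

Suppose that $\sigma$ and $\sigma'$ share a facet. A simplex of $P$ above that facet belongs to two $b$--simplices. Either they lie above $\sigma$ and $\sigma'$ respectively, with equal signs, or they lie above the same simplex, with opposite signs. So $\nu(\sigma)$ and $\nu(\sigma')$ agree on the facet. The $b$--simplices around any simplex of $B$ are connected through facets containing it. Hence restriction defines $\nu$ consistently on all simplices.

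Next we remove the signs. For a simplicial set $\Phi$, let $\mathbb A(\Phi)$ be the simplicial set of finite rational combinations of simplices with coefficient sum $1$. Let $\mathbb P(\Phi)$ be the part with nonnegative coefficients. We claim that $\mathbb P(\Phi)\to\mathbb A(\Phi)$ is a weak equivalence if $\Phi$ is connected.

Both are connected. Fix a base vertex $*$. The combinations with coefficients in $\frac1d\Integral$ form a copy of the symmetric product $\mathrm{SP}^d\Phi$ in $\mathbb P(\Phi)$, and a copy of the reduced free abelian group $\tilde\Integral[\Phi]$ in $\mathbb A(\Phi)$. These copies exhaust $\mathbb P(\Phi)$ and $\mathbb A(\Phi)$. By \cite{DT}, the map $\mathrm{SP}^\infty\Phi\to\tilde\Integral[\Phi]$ is a weak equivalence.

An element of $\pi_i\mathbb A(\Phi)=\tilde H_i(\Phi;\Rational)$ has the form $z/k$ with $z$ integral. For all large $d$, the class $z$ and its multiples come from $\pi_i\mathrm{SP}^d\Phi$. If $k$ divides $d$, the multiple $(d/k)z$ maps to $z/k$. This proves surjectivity. Now let $x\in\pi_i\mathbb P(\Phi)$ become trivial in $\mathbb A(\Phi)$. For some $d$, it is represented in $\mathrm{SP}^d\Phi$ and dies in the corresponding copy of $\tilde\Integral[\Phi]$. So it dies in some $\mathrm{SP}^{kd}\Phi$ after adding base points. In other words, $a_*x$ is trivial, where $a(\nu)=\frac1k\nu+\frac{k-1}k*$. The identity of $\mathbb P(\Phi)$ is the diagonal map to $\mathbb P(\Phi)^k$ followed by averaging. Hence $x=(a_*x)^k$ is trivial, which proves the claim.

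Finally, the Kan fibration $\mathrm{Sing}\,Y\to\mathrm{Sing}\,B$ retracts fiberwise onto a minimal subfibration, which is locally trivial with a connected fiber $\Phi$. Apply $\mathbb P$ and $\mathbb A$ to it fiberwise. We obtain locally trivial maps $\mathbb P_B\subset\mathbb A_B\to\mathrm{Sing}\,B$, whose realizations are Serre fibrations; see \cite[Chapters III and VI]{GZ} for these facts. By the claim, $\mathbb P_B\to\mathbb A_B$ is a weak equivalence.

After ordering the vertices of $B$ and applying the retraction, $\nu$ defines a map $B\to|\mathbb A_B|$ above the identity. Homotope it into $|\mathbb P_B|$, and then to a simplicial map on an iterated barycentric subdivision of $B$ \cite{Kan}. Let $\psi$ be its projection to $B$. Multiplying all the coefficients by a common denominator $D$ gives $\mu$.
\end{proof}

\begin{lemma}\label{union}
Let $\kappa=(2m+3)\delta$. If an $(m,4\kappa)$--sparse family has connected union, then the union is $\kappa$--quasiconvex.
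\end{lemma}

\begin{proof}
A \emph{chain} is a finite sequence of members in which consecutive members meet. Fix a vertex $o$ and a finite subfamily. For each real $t$, we claim the following.
\begin{itemize}
\item[$(*_t)$] If all members of a chain $C_0,\dots,C_l$ in the subfamily have distance at least $t$ from $o$, then $(x|y)_o\geq t-\kappa$ for all vertices $x\in C_0$ and $y\in C_l$.
\end{itemize}
This is vacuous for large $t$, so it suffices to deduce $(*_t)$ from $(*_{t+\kappa})$.

Take a shortest chain that violates $(*_t)$. Its members are distinct. Call a member \emph{near} if its distance from $o$ is less than $t+\kappa$. In each near member $C_i$ with $i<l$, pick a vertex $z_i$ closest to $o$. By minimality, $(z_i|z_j)_o\geq t-\kappa$, and so
$$\dist(z_i,z_j)<2(t+\kappa)-2(t-\kappa)=4\kappa.$$
By sparseness, the chain has at most $m+1$ near members, counting $C_l$. The other members form at most $m+2$ subchains, to which $(*_{t+\kappa})$ applies. Two vertices of a single member have Gromov product at least $t-\delta$, by convexity and (\ref{gromov}). Thus $x$ and $y$ are joined by at most $2m+3$ steps, each with Gromov product at least $t-\delta$. By (\ref{gromov}), $(x|y)_o\geq t-\delta-(2m+2)\delta=t-\kappa$. This contradiction proves the claim.

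Any two vertices $x,y$ of the union are joined by a chain. If $o\in[x,y]$, then $(x|y)_o=0$. The claim shows that $o$ is within $\kappa$ of that chain.
\end{proof}

\begin{notation}\label{constants}
Given $m$, let $\kappa$ be the constant of Lemma \ref{union} for $2^m$. Choose an integer $r\geq1$ such that the convex hull of any $\kappa$--quasiconvex subcomplex lies within $r-1$ of it. Set
$$R(X,m)=4\kappa+mr\dim X.$$
For a family $(C_i)$, let $\cN(\rho)$ be the nerve of $(C_i^{+\rho})$. For a simplex $\tau$ of $\cN(\rho)$, write $C_\tau^\rho=\bigcap_{i\in\tau}C_i^{+\rho}$. Let $P_k(\rho)$ be the poset of the simplices of $\cN(\rho)$ with at least $k$ vertices. We identify posets with their realizations.
\end{notation}

If $(C_i)$ is $(m,R(X,m))$--sparse and $0\leq\rho\leq mr$, then $(C_i^{+\rho})$ is $(m,4\kappa)$--sparse, so $(C_\tau^\rho)_\tau$ is $(2^m,4\kappa)$--sparse. By Lemma \ref{union},
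\begin{equation}\label{quasiconvex}
\text{every connected union of sets }C^\rho_\tau\text{ is }\kappa\text{--quasiconvex.}
\end{equation}

\begin{lemma}\label{nerve}
Let $G'$ have finite index in $G$, and let $(C_i)$ be a $G'$--invariant $(m,R(X,m))$--sparse family. Let $k\geq1$ and $0\leq\rho\leq(m-1)r$.
\begin{enumerate}
\item The components of $P_k(\rho)$ form finitely many $G'$--orbits, and their stabilizers are quasiconvex.
\item The inclusion of each component of $P_k(\rho)$ into $P_k(\rho+r)$ is null-homotopic.
\end{enumerate}
\end{lemma}

\begin{proof}
For a cube $Q$, put $\tau_\rho(Q)=\{i\colon Q\subset C_i^{+\rho}\}$. The cubes with $|\tau_\rho(Q)|\geq k$ form a $G'$--invariant subcomplex $U_k(\rho)$. The map $\tau_\rho$ from its face poset to $P_k(\rho)$ is equivariant and order-reversing. The preimage of $\{\tau'\colon\tau'\supset\tau\}$ is the face poset of the contractible complex $C^\rho_\tau$. So $\tau_\rho$ is a homotopy equivalence \cite[Proposition 1.6]{Quillen}.

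Since $U_k(\rho)/G'$ is compact, the components of $U_k(\rho)$ form finitely many orbits, and each component $U$ has a cocompact stabilizer. By (\ref{quasiconvex}), $U$ is $\kappa$--quasiconvex. This proves (1).

The convex hull of $U$ is contractible, and it lies in $U_k(\rho+r)$ by the choice of $r$. So $\tau_{\rho+r}$ is null-homotopic on $U$. Since $\tau_\rho(Q)\subset\tau_{\rho+r}(Q)$ for all $Q$, the two maps from $U$ to $P_k(\rho+r)$ are homotopic. This proves (2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lifting}]
Take $p,q,\psi,D,\mu$ from Lemmas \ref{fibration} and \ref{multisection}. Choose $\varepsilon$ such that every subset of $B$ of diameter at most $(2m+1)\varepsilon$ lies in the open star of a vertex. Take $R(X,m)$ from Notation \ref{constants}.

Any point of $C_i^{+mr}$ is joined to $C_i$ by a path covered by at most $m$ members. So $F(C_i^{+mr})$ has diameter at most $(2m+1)\varepsilon$. Choose a vertex $f(i)$ of $B$ whose open star contains this set, in a $G'$--invariant way. Then $f\colon\cN(mr)\to B$ is simplicial.

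An \emph{enumeration} on $P_k(\rho)$ assigns to each $\tau$ an ordering $(s_1(\tau),\dots,s_D(\tau))$ of $\mu(f(\tau))$, such that $s_a(\tau')$ restricts to $s_a(\tau)$ whenever $\tau\subset\tau'$. By downward induction on $k$, we construct an enumeration on $P_k((k-1)r)$ that is invariant under a finite-index subgroup $G_k$ of $G'$. For $k=m+1$ the poset is empty.

Suppose that we have a $G_{k+1}$--invariant enumeration on $P_{k+1}(kr)$. Fix an ordering of $\mu(\sigma)$ for every simplex $\sigma$ of $B$. This defines $s_a(\theta)$ for the simplices $\theta$ of $\cN(kr)$ with exactly $k$ vertices. For $\tau\supsetneq\theta$, let $\pi_{\tau\theta}$ be the lexicographically first permutation such that $s_a(\tau)$ restricts to $s_{\pi_{\tau\theta}(a)}(\theta)$ for all $a$. It exists by Lemma \ref{multisection}. To inclusions within $P_{k+1}(kr)$, assign the identity permutation. If $\theta\subsetneq\tau\subset\tau'$, then $\pi_{\tau\theta}=\pi_{\tau'\theta}$. So these permutations define a $D$--sheeted covering space of $P_k(kr)$. Its vertex $(\tau,a)$ is labeled by $s_a(\tau)$, and the labels are compatible with restriction along every edge. The group $G_{k+1}$ acts on it by $\gamma(\tau,a)=(\gamma\tau,a)$, preserving the labels.

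By Lemma \ref{nerve}(2), this covering is trivial over each component of $P_k((k-1)r)$. The stabilizer of a component permutes the $D$ sheets above it. By Lemma \ref{nerve}(1), the kernel of this permutation action is quasiconvex, hence separable, and there are finitely many orbits of components. So $G_{k+1}$ has a finite-index normal subgroup $G_k$ which meets each stabilizer inside the corresponding kernel. We can now number the sheets $G_k$--invariantly. Their labels give the required enumeration.

For $k=1$, the maps $s_1(\tau)\circ f|_\tau$ fit together to a $G_1$--invariant map $\hat f\colon\cN(0)\to Y$ with $p\hat f=\psi f$. Define $\lambda\colon\tilde X\to\cN(0)$ by sending the barycenter of each cube $Q$ to the barycenter of $\tau_0(Q)$, and extending affinely on the barycentric subdivision. This map is equivariant, and it is a homotopy equivalence by the proof of Lemma \ref{nerve}. If $\lambda(x)$ has a nonzero $i$--th coordinate, then $x\in C_i^{+1}$, so $F(x)$ is in the open star of $f(i)$. Hence $f\lambda(x)$ lies in the smallest simplex containing $F(x)$. It follows that $f\lambda$ and $F$ are invariantly homotopic.

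Let $G''=G_1$, and let $g$ be induced by $q\hat f\lambda$. Then $g^*u_j=(\psi f\lambda)^*c_j=F^*c_j$. The homomorphism $g_*$ is induced by the invariant map $q\hat f$ on the simply connected complex $\cN(0)$. It therefore kills every element that fixes a vertex of $\cN(0)$.
\end{proof}

\section{Writing classes in terms of walls}\label{Sec-generation}

Here we obtain a first expression for the classes that we want to realize. It gives no control on the distances between walls.

\begin{lemma}\label{generation}
Let $X_0$ be a compact connected directly special cube complex with word-hyperbolic fundamental group $G$. Then $X_0$ has a cubical subdivision $X$ with the following property. For every $k\geq2$, each class in $H^k(G;\Rational)$ is equal in $\cH^k$ to a rational combination of products of $k$ wall classes.
\end{lemma}

We begin with a way to recognize wall classes.

\begin{lemma}\label{recognize}
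Let $G'$ have finite index in $G$, and let $(C_i)_{i\in I}$ be a $G'$--invariant $(m,R(X,m))$--sparse cover. Any homomorphism $\xi\colon G'\to\Integral$ that vanishes on the stabilizer of every $i\in I$ is a wall class.
\end{lemma}

\begin{proof}
Choose $y\colon I\to\Integral$ with $y(\gamma i)=y(i)+\xi(\gamma)$. For a vertex $x$, put $\phi(x)=\max\{y(i)\colon x\in C_i\}$. For $t\in\Integral$, let $\phi_t$ be the indicator function of $\{\phi>t\}$. Then $\xi$ is represented by $\ud\phi=\sum_t\ud\phi_t$.

Let $U_t$ be the union of the sets $C_i^{+1}\cap C_j^{+1}$ with $y(i)>t\geq y(j)$. It contains every cube on which $\phi_t$ is not constant. Let $U$ be a component of $U_t$. The cellular cochain that equals $\ud\phi_t$ on the edges of $U$, and vanishes on all other edges, is therefore a cocycle. Let $h$ be its primitive with $h=\phi_t$ on $U$. Then $h$ is constant on each cube not contained in $U$. Every vertex is joined to $U$ by a path with no edge in $U$, so $h$ takes values in $\{0,1\}$.

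Take the convex hull of $U$ as the carrier of $h$. By (\ref{quasiconvex}), it lies within $r-1$ of $U$. Each vertex lies in only finitely many $U_t$, so these walls, indexed by the pairs $(t,U)$, form a locally finite family. The family is $G'$--equivariant, and its class is $\xi$.
\end{proof}

Coorient the hyperplanes of $X_0$. Let $X$ be obtained by dividing each edge of $X_0$ into $M$ equal parts. If an edge is dual to the hyperplane $H$, give its $i$--th part the \emph{color} $(H,i\bmod2)$. Give parallel edges of $X$ the same color. The number of colors is at most $n$, where $n$ is twice the number of hyperplanes of $X_0$. This bound does not depend on $M$.

Say that two colors \emph{commute} if their hyperplanes in $X_0$ cross. Since $X_0$ is directly special, each vertex of $X$ has at most one edge of each color. Moreover, two edges at a vertex span a square exactly when their colors commute. Each color $a$ thus acts on the vertices of $X$ as an involution, which exchanges the ends of every edge of color $a$ and fixes the other vertices. If $a$ and $a'$ commute and one end of an $a$--edge has an $a'$--edge, then so does the other end. Hence the two involutions commute.

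A \emph{marked cover} consists of a finite, possibly disconnected, covering space $X'\to X$, a set of \emph{active} hyperplanes of $X'$, and a map $f$ from the vertices of $X'$ to those of $X$. For each edge $xy$ of $X'$ of color $a$, we require
$$f(y)=\begin{cases}a\cdot f(x)&\text{if the edge is dual to an active hyperplane,}\\ f(x)&\text{otherwise.}\end{cases}$$
This is a variant of the canonical retraction of \cite{HW}, in the form given in \cite{Shepherd}. The map $f$ extends to a cellular map $X'\to X$. Namely, a cube at $x$ is projected onto the cube at $f(x)$ spanned by those of its active colors that occur at $f(x)$.

Let $T(X')$ be the endomorphism of $H^*(X;\Rational)$ given by $f^*$ followed by the transfer of the covering. On cellular cochains, it is a sum of one contribution from each cube of $X'$. That contribution depends only on the restrictions of $f$ and of the covering map to the cube.

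\begin{lemma}\label{thinning}
For every integer $R\geq1$, the identity of $H^*(X;\Rational)$ is a rational combination of maps $T(X')$, where each $X'$ is a connected marked cover whose active hyperplanes of each color lift to an $R$--separated wall system in $\tilde X$.
\end{lemma}

\begin{proof}
The trivial cover, with all hyperplanes active and $f=\mathrm{id}$, has $T=\mathrm{id}$. We treat the colors one at a time. Let $X'$ be a connected marked cover and let $a$ be a color. It suffices to write $T(X')$ as a combination of the maps $T$ of marked covers above $X'$, in which the color $a$ has the required property, and the active hyperplanes of the other colors are the preimages of those of $X'$. Disconnected covers are allowed here, since $T$ is additive over components.

Pulling back to a finite cover of $X'$ multiplies $T$ by the degree. By Lemma \ref{orbits}, we may therefore assume that the lifts of each single hyperplane of $X'$ are $R$--separated.

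Define a covering $E\to X'$ whose vertices are the pairs $(x,z)$, with $x$ a vertex of $X'$ and $z$ a vertex of $X$. An edge $xy$ lifts to an edge from $(x,z)$ to $(y,a'z)$ if it is active and has a color $a'\neq a$. Otherwise it lifts to an edge from $(x,z)$ to $(y,z)$. Squares lift because the involutions commute. Mark $E$ by $(x,z)\mapsto z$, with no active hyperplane of color $a$.

Let $W$ be an active hyperplane of $X'$ of color $a$, with embedded carrier $W\times[0,1]$. For $i\in\{0,1\}$, this carrier has a lift to $E$ on which the marking is $(x,t)\mapsto f(x,i)$. Call it the lift of \emph{type $i$}. Take $2R$ copies $E_1,\dots,E_{2R}$ of $E$. Remove $W\times(0,1)$ from $X'$. Remove its lift of type $0$ from $E_1,\dots,E_R$, and its lift of type $1$ from $E_{R+1},\dots,E_{2R}$. Each removal leaves a lower face $W\times\{0\}$ and an upper face $W\times\{1\}$.

Now put the $2R+1$ removed pieces back in different places. In the cyclic sequence
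$$X',\ E_1,\ \dots,\ E_R,\ E_{R+1},\ \dots,\ E_{2R},\ X',$$
join the lower face of each term to the upper face of the next. Use the pieces of type $0$ for the first $R$ joints, the active piece for the middle joint, and the pieces of type $1$ for the last $R$ joints. The markings agree on all faces.

Do this for each of the $s$ active hyperplanes of color $a$, with new copies of $E$ each time. The result is a marked cover $X''$ above $X'$. Its cubes are those of $X'$ and of $2Rs$ copies of $E$, with the same maps to $X$. Hence
$$T(X')=T(X'')-2Rs\cdot T(E).$$
A path between two different active carriers of color $a$ in $X''$ crosses at least $2R$ joints. Two lifts to $\tilde X$ of the same active hyperplane lie above one hyperplane of $X'$, so they are more than $R$ apart. Thus $X''$ and $E$ are as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{generation}]
Since $H^*(G;\Rational)$ is finite-dimensional, it suffices to treat one class $c\in H^k(X_0;\Rational)$, for all large $M$. Embed $X_0$ as a retract of an oriented connected closed smooth manifold $B$, such as the double of a regular neighborhood in a Euclidean space of large dimension. Extend $c$ to $B$. Let $Z$ be the increasing union of the tori $(T^k)^l$, $l\geq1$, and let $u$ be the sum of the orientation classes of the factors $T^k$. Then $(Z,u)$ is admissible.

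Take $m=2^n$, and take $\varepsilon$ from Lemma \ref{lifting}. Neither depends on $M$. Choose $M$ so large that, for each vertex of $X$, the vertices within distance $n$ of it span a subcomplex of diameter less than $\varepsilon$ in $B$. Apply Lemma \ref{thinning} with an integer at least $2R(X,m)$, and consider one of the resulting marked covers $(X',f)$.

Apply Lemma \ref{chambers} to the active hyperplanes, with one wall system for each color. We obtain an $(m,R(X,m))$--sparse cover. In each member $C$, the distinguished vertex $x$ is separated from any other vertex $y$ by at most $n$ active hyperplanes. A geodesic from $x$ to $y$ crosses only the separating hyperplanes, once each. So $f(x)$ and $f(y)$ are at most $n$ edges apart, and $f(C)$ has diameter less than $\varepsilon$ in $B$.

Lemma \ref{lifting} gives a map $g$ from a finite cover of $X'$ to $Z$ with $g^*u=f^*c$. Its image lies in a finite torus. The coordinate classes of that torus pull back to wall classes, by Lemma \ref{recognize}. Hence $f^*c$ is a sum of products of $k$ wall classes. The same holds for its transfer $T(X')c$, which is a sum of conjugates of $f^*c$. Finally, $c$ is a rational combination of the classes $T(X')c$.
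\end{proof}

\section{The walls in a product can be spread apart}\label{Sec-spreading}

We now improve the expression of Lemma \ref{generation}. The point of the next statement is that $s$ does not depend on $R$.

\begin{lemma}\label{spreading}
Let $\omega\in\cH^k$ be a product of $k\geq2$ wall classes. Then there is an integer $s$ with the following property. For every $R\geq1$, there are $R$--separated wall systems $\cW_{i,j}$ and integers $L_i$, such that
$$\omega=\sum_{i=1}^sL_i\,[\cW_{i,1}]\smile\dots\smile[\cW_{i,k}].$$
\end{lemma}

The \emph{crossing graph} of a pair of wall systems $(\cW,\cV)$ has vertex set $\cW\sqcup\cV$, and an edge between $w\in\cW$ and $v\in\cV$ whenever $N_w$ meets $N_v$. Call the pair \emph{elementary} if the following hold for some finite-index subgroup acting on both systems.
\begin{itemize}
\item The crossing graph is a forest.
\item The stabilizers of its components are quasiconvex.
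\item The stabilizers of distinct components intersect trivially.
\end{itemize}
These conditions pass to smaller finite-index subgroups. Call a pair \emph{tame} if it consists of subsystems of an elementary pair. Tameness passes to subsystems.

\begin{lemma}\label{tame}
For any pair $(\cW,\cV)$, there is a finite-index subgroup $G'$ such that any $G'$--orbit in $\cW$ and any $G'$--orbit in $\cV$ either form a tame pair or have no crossing.
\end{lemma}

\begin{proof}
By Lemma \ref{orbits}, choose $G_1$ whose orbits in $\cW$ and in $\cV$ are $2R(X,2)$--separated. There are finitely many pairs of orbits, so we may assume that $\cW$ and $\cV$ are single $G_1$--orbits. Their carriers then form a $(2,R(X,2))$--sparse family, and $\cN(0)$ is the crossing graph. It is a subgraph of the graph $\cN(r)$. By Lemma \ref{nerve} with $k=1$, its components are null-homotopic in $\cN(r)$, so they are trees. They form finitely many orbits and have quasiconvex stabilizers.

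For a component $\mathcal T$, Theorem \ref{virtual}(2) gives a finite-index subgroup $G_{\mathcal T}$ of $G_1$ in which the stabilizer of $\mathcal T$ is malnormal. The vertices of $G_{\mathcal T}\cdot\mathcal T$ form an elementary pair. Choose these subgroups for orbit representatives, and use their conjugates for the other components. Let $G'$ be a finite-index normal subgroup of $G_1$ contained in all of them. If $w$ and $v$ cross, they lie in some $\mathcal T$, and then $G'w$ and $G'v$ lie in the corresponding elementary pair.
\end{proof}

\begin{lemma}\label{levels}
Let $(\cW,\cV)$ be a tame pair. For every $R\geq1$, there are $R$--separated subsystems $\cW'\subset\cW$ and $\cV'\subset\cV$ and an integer $L>0$, such that
$$[\cW]\smile[\cV]=L\,[\cW']\smile[\cV'].$$
\end{lemma}

\begin{proof}
Let $(\hat\cW,\hat\cV)$ be an elementary pair containing $(\cW,\cV)$. In this proof, a \emph{tree} is a component of its crossing graph. Choose a finite-index subgroup $G_1$ for which this pair is elementary, which preserves $\cW$ and $\cV$, and whose orbits in them are $R$--separated. Denote the orbits by $\cW_a$ and $\cV_b$.

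\emph{Step 1. Signs.}
Let $y_a$ be an integer-valued primitive of $\sum_{w\in\cW_a}\ud h_w$. The carriers in $\cW_a$ are disjoint, so $y_a-h_w$ is a constant $t_w$ on $N_w$. Put $\mathrm{sg}(w)=(-1)^{t_w}$. Let $f_a$ be the remainder of $y_a$ modulo $2$, with values in $\{0,1\}$. Define $\mathrm{sg}(v)$ and $f_b$ for $\cV_b$ in the same way. Then
\begin{equation}\label{signs}
\ud f_a=\sum_{w\in\cW_a}\mathrm{sg}(w)\,\ud h_w,\qquad \ud f_b=\sum_{v\in\cV_b}\mathrm{sg}(v)\,\ud h_v.
\end{equation}
Give the remaining walls of $\hat\cW$ and $\hat\cV$ the sign $+1$. Let $G_2$ be the finite-index subgroup of $G_1$ on which all the classes $[\cW_a]$ and $[\cV_b]$ take even values. It preserves the signs and the functions $f_a$ and $f_b$.

\emph{Step 2. Levels.}
On each tree, there is an integer-valued function $\ell$ which is even on $\hat\cW$, is odd on $\hat\cV$, and satisfies
\begin{equation}\label{level}
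\ell(v)-\ell(w)=\mathrm{sg}(w)\,\mathrm{sg}(v)
\end{equation}
on every edge with $w\in\hat\cW$ and $v\in\hat\cV$. It is unique up to an even constant.

Let $\mathcal T_1,\dots,\mathcal T_p$ represent the $G_2$--orbits of trees. Their stabilizers $H_1,\dots,H_p$ form a malnormal family of quasiconvex subgroups of $G_2$. Each $H_i$ shifts $\ell$ by a homomorphism $\phi_i\colon H_i\to\Integral$. Take $\dot H_i$ from Theorem \ref{virtual}(3). For every even $L\geq4$, we obtain a finite-index normal subgroup $G(L)$ of $G_2$ with
\begin{equation}\label{command}
G(L)\cap H_i=\dot H_i\cap\phi_i^{-1}(L\Integral)\quad\text{for all }i.
\end{equation}
The stabilizer of any tree in $G(L)$ preserves $\ell$ modulo $L$. So there is a $G(L)$--invariant function $\ell\colon\hat\cW\sqcup\hat\cV\to\Integral/L\Integral$ which satisfies (\ref{level}) and the parity condition.

\emph{Step 3. All levels carry the same class.}
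Let $\alpha=(O,a,b)$, where $O$ is a $G(L)$--orbit of trees. There are finitely many such triples. For $t\in\Integral/L\Integral$, put
$$c(\alpha,t)=\sum\ud h_w\smile\ud h_v,$$
summing over the edges $wv$ in $O$ with $w\in\cW_a$, $v\in\cV_b$, and $\{\ell(w),\ell(v)\}=\{t,t+1\}$. These are $G(L)$--invariant cocycles. Their sum over all $\alpha$ and $t$ represents $[\cW]\smile[\cV]$.

By (\ref{signs}) and (\ref{level}), we have
\begin{align*}
c(\alpha,t)-c(\alpha,t-1)&=\Big(\sum_{w\in\cW_a\cap O,\ \ell(w)=t}\mathrm{sg}(w)\,\ud h_w\Big)\smile\ud f_b&&\text{for even }t,\\
c(\alpha,t-1)-c(\alpha,t)&=\ud f_a\smile\Big(\sum_{v\in\cV_b\cap O,\ \ell(v)=t}\mathrm{sg}(v)\,\ud h_v\Big)&&\text{for odd }t.
\end{align*}
The sums in parentheses are $G(L)$--invariant cocycles, and $f_a,f_b$ are invariant functions. So the class of $c(\alpha,t)$ in $H^2(G(L);\Rational)$ does not depend on $t$. For any choice of even levels $t(\alpha)$, it follows that
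\begin{equation}\label{choice}
[\cW]\smile[\cV]=L\sum_\alpha[c(\alpha,t(\alpha))].
\end{equation}

\emph{Step 4. Choosing the levels.}
For even $t$, define the $G(L)$--invariant \emph{block}
$$\mathcal B(\alpha,t)=\{w\in\cW_a\cap O\colon\ell(w)=t\}\sqcup\{v\in\cV_b\cap O\colon\ell(v)=t+1\}.$$
Say that $(\alpha,t)$ and $(\alpha',t')$ \emph{conflict} if $\alpha\neq\alpha'$, and some carrier in the first block is within $R$ of some carrier in the second. This includes the case where the blocks share a wall.

We bound the number of conflicts of a block independently of $L$. Let $A_1$ bound the number of $\dot H_i$--orbits of pointed walls in $\mathcal T_i$, for all $i$. By (\ref{command}), two pointed walls in the same $\dot H_i$--orbit and at the same level modulo $L$ lie in the same $G(L)$--orbit. Since $G(L)$ is normal, the corresponding statement holds in every tree. So each block contains at most $A_1$ orbits of pointed walls under $G(L)$. Let $A_2$ bound the number of walls of $\cW\sqcup\cV$ whose carriers meet any given ball of radius $R$. Let $A_3$ bound the number of indices $a$ and the number of indices $b$. Each wall lies in at most $A_3$ blocks. Taking these bounds positive, we see that each $(\alpha,t)$ has at most $\Delta=A_1A_2A_3$ conflicts.

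Haxell's theorem \cite{Haxell} states that if the vertices of a finite graph of maximum degree at most $\Delta$ are partitioned into sets of size at least $2\Delta$, then some independent set meets every part. Take $L=4\Delta$, and partition the pairs $(\alpha,t)$ according to $\alpha$. We obtain even levels $t(\alpha)$ with no conflicts.

Let $\cW'$ and $\cV'$ consist of the walls in the chosen blocks. Two walls of $\cW'$ either belong to the same $\cW_a$, or belong to different chosen blocks. In both cases they are more than $R$ apart. The same holds for $\cV'$. The chosen blocks are disjoint, and a wall of $\cW'$ can cross a wall of $\cV'$ only within one block. Hence
$$\Big(\sum_{w\in\cW'}\ud h_w\Big)\smile\Big(\sum_{v\in\cV'}\ud h_v\Big)=\sum_\alpha c(\alpha,t(\alpha)).$$
The lemma follows from (\ref{choice}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{spreading}]
Write $\omega=[\cW_1]\smile\dots\smile[\cW_k]$. Choose one finite-index subgroup that satisfies Lemma \ref{tame} for all the consecutive pairs $(\cW_j,\cW_{j+1})$. Split each system into orbits and expand the product. A term vanishes if two consecutive factors have no crossing. We are left with some number $s$ of terms, in each of which all consecutive pairs are tame.

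Given $R$, apply Lemma \ref{levels} in each term to the first and second factors, then to the second and third, and so on. Each application only passes to subsystems. It therefore preserves tameness, and also the separation already achieved. The number of terms does not change.
\end{proof}

\section{Proof of the main theorems}\label{Sec-main}

\begin{proof}[Proof of Theorem \ref{main_general}]
We may replace $G$ by a finite-index subgroup. So assume $G=\pi_1(X)$, where $X$ satisfies Lemma \ref{generation}. Put $V=\bigoplus_jH^{k_j}(G;\Rational)$. We may assume $V\neq0$, since otherwise a constant map suffices.

Apply Lemmas \ref{generation} and \ref{spreading} to a basis of each summand of $V$. Give every factor of every resulting product its own index. We obtain an integer $n$, and a partition of $\{1,\dots,n\}$ into intervals. The intervals are grouped into families $\mathcal J_j$, and those in $\mathcal J_j$ have $k_j$ elements. For every $R\geq1$, there are $2R$--separated wall systems $\cW_1,\dots,\cW_n$ and linear functions $t_J\colon V\to\Rational$, such that
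\begin{equation}\label{expansion}
e_j=\sum_{J\in\mathcal J_j}t_J(e)\prod_{i\in J}[\cW_i]\quad\text{for all }e=(e_j)\in V.
\end{equation}
The number $n$ and the partition do not depend on $R$.

Let $B=\Real^n/\Integral^n$, with coordinate classes $\theta_1,\dots,\theta_n$, and put
$$c_j=\sum_{J\in\mathcal J_j}\ \prod_{i\in J}\theta_i\in H^{k_j}(B;\Rational).$$
Take $m=2^n$, and take $\varepsilon$ from Lemma \ref{lifting}. Now fix an expansion (\ref{expansion}) for $R=R(X,m)$. Lemma \ref{chambers} gives an $(m,R(X,m))$--sparse cover. Let $y_i$ be a primitive of $\sum_{w\in\cW_i}\ud h_w$, extended multilinearly over the cubes. It varies by at most $2$ on each member of the cover.

Fix a rational $\beta>0$ with $2\beta\sqrt n<\varepsilon$. The inequalities
$$|t_J(e)|<\beta^{|J|}\quad\text{for all }J$$
define a neighborhood of the origin in $V\otimes\Real$. Let $e$ be a rational point in it. Choose rational numbers $s_i$ with $|s_i|\leq\beta$ and $\prod_{i\in J}s_i=t_J(e)$ for every $J$. The map
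$$F=(s_1y_1,\dots,s_ny_n)\colon\tilde X\to\Real^n/\Integral^n$$
is invariant under a finite-index subgroup on which all the classes $s_i[\cW_i]$ are integral. It sends each member of the cover to a set of diameter less than $\varepsilon$. By (\ref{expansion}), $F^*c_j=e_j$ in $\cH^*$. Lemma \ref{lifting} now provides the subgroup and the map $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_euler}]
Let $Z$ be the classifying space of $\mathrm{Diff}_+^\infty(S^1)$ with the discrete topology. Morita proved that all powers of the rational Euler class of $Z$ are nonzero \cite{Morita}; see also \cite{GS}. So Theorem \ref{main_general} applies in case (B). The map $g\colon BG'\to Z$ comes from a homomorphism $G'\to\mathrm{Diff}_+^\infty(S^1)$ with Euler class $e|_{G'}$. Finally, $H^2(G;\Real)$ is finite-dimensional and $|\langle e,z\rangle|\leq\|e\|_\infty\|z\|_1$ for all $z\in H_2(G;\Real)$. So every neighborhood of the origin contains all classes of sufficiently small Gromov norm.
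\end{proof}

\begin{proof}[Proof of Corollary \ref{main_corollary}]
For (1), apply Theorem \ref{main_euler} to $e(\eta)/l$. We obtain a smooth flat circle bundle $\eta'$ over a finite cover, such that $l\cdot e(\eta')-e(\eta)$ is torsion in integral cohomology. A torsion class of degree $2$ is the Bockstein of a homomorphism to a finite cyclic group, so it vanishes in a further finite cover.

For (2), apply case (A) of Theorem \ref{main_general} with $Z=N$.

For (3), let $Z$ be the classifying space of the stable mapping class group. Its rational cohomology is the polynomial ring on the Miller--Morita--Mumford classes \cite{MW}, so case (C) applies. By compactness, the resulting map factors through the classifying space for some finite genus.
\end{proof}

\section{Further discussion}\label{Sec-discussion}

Hyperbolicity cannot be omitted from Theorem \ref{main_euler}, even for bounded classes. Let $G$ be the product of two closed hyperbolic surface groups, and let $e$ be a nonzero rational multiple of the sum of the two orientation classes. Every finite-index subgroup contains a product $G_1\times G_2$ with $e$ nonzero on both factors. Suppose that $e$ is the Euler class of an action of this product. Then $G_1$ has no finite orbit, so it has a unique minimal set, which $G_2$ preserves. After collapsing the gaps, $G_1$ acts minimally. The image of $G_2$ then acts freely, so it is abelian by H\"older's theorem, and its real Euler class vanishes. This is a contradiction. See \cite{Ghys} for the facts used here.

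The condition on powers in case (B) is also necessary, if the conclusion is to hold for every $G$. Indeed, suppose $u^l=0$ with $u$ of even degree $k$. Take an oriented closed hyperbolic manifold of dimension $kl$ with cubulated fundamental group. By Lemma \ref{generation}, some finite cover maps to $(T^k)^l$ with nonzero degree. That cover has a class $e$ of degree $k$ with $e^l\neq0$, and no nonzero multiple of $e$ is virtually pulled back from $u$.

We do not know whether a relation $u^l=0$ can be allowed when $e^l=0$ as well. Our proof needs such a relation to hold on the auxiliary torus, and not only on $X$. A positive answer would show that every small rational class of degree $2$ on a closed hyperbolic $3$--manifold is virtually pulled back from a hyperbolic surface. The action in Theorem \ref{main_euler} could then be chosen projective in dimension $3$.

Finally, the constant $\epsilon$ passes through separability and the malnormal special quotient theorem, and we have no estimate for it. The proof does not reach the boundary of the Milnor--Wood ball, and in dimension $3$ it gives no taut foliation on the manifold itself. What it shows is that the classes in Question \ref{question} include all the rational points of one ball about the origin, and are contained in another. Their precise shape for hyperbolic manifolds of dimension at least $4$ remains to be determined.

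\end{document}
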